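\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\rot}{rot}

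\begin{document}

\title[Finitely many periodic points and no flow factor]{Area preserving diffeomorphisms of surfaces with finitely many periodic points and no flow factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed oriented surface of genus $g\geq 2$, we construct $C^\infty$ area preserving diffeomorphisms with exactly $2g-2$ periodic points, all hyperbolic, no iterate of which is semi-conjugate by a non constant map to the time one map of a continuous surface flow. They preserve no foliation, and the only homeomorphisms commuting with them are their powers.

These properties are generic in the closure of the time one maps of area preserving flows without saddle connection. The proof makes the Anosov--Katok method work on surfaces that carry no circle action.
\end{abstract}

\maketitle

\noindent{\bf Keywords:} Area preserving diffeomorphism, semi-conjugacy, approximation by conjugation, non-twist map

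\medskip
\noindent{\bf MSC 2020:} 37E30, 37E35, 37C15, 37E40

\tableofcontents

\section{Introduction}

\subsection{Conservative flows and their time one maps}

Let $S$ be a closed connected oriented surface of genus $g\geq 2$, let $\omega$ be a smooth area form of total area $1$, and let $\lambda$ be the associated measure. We fix a Riemannian distance $d$ on $S$. The group $\Diff^\infty_{\omega,*}(S)$ of smooth diffeomorphisms that preserve $\omega$ and are isotopic to the identity is a Polish space for the $C^\infty$ topology.

A smooth vector field $X$ is \emph{conservative} if its flow $(\varphi^X_t)$ preserves $\omega$, that is, if $i_X\omega$ is closed. A \emph{saddle connection} is a non constant orbit that converges to a zero of $X$ both in the past and in the future. We write $\cX$ for the set of conservative vector fields whose zeros are non degenerate saddles and which have no saddle connection, and we set
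\[\cT=\{\varphi_1^X \mid X\in\cX\},\qquad \cA=\overline{\cT}\subset \Diff^\infty_{\omega,*}(S).\]
Translation flows provide examples: if $\phi$ is a holomorphic $1$-form with simple zeros, then the vector field defined by $i_X\omega=\mathrm{Re}(e^{i\vartheta}\phi)$ belongs to $\cX$ for all but countably many $\vartheta$. A map in $\cT$ has exactly $2g-2$ periodic points, namely the saddles.

If $f$ is isotopic to the identity and preserves a probability measure $\mu$, the \emph{rotation vector} $\rot_f(\mu)\in H_1(S,\R)$ is the class whose pairing with a closed $1$-form $\beta$ is the $\mu$-average of the integral of $\beta$ along the paths $t\mapsto f_t(z)$, where $(f_t)$ is an isotopy from the identity to $f$. Since $g\geq 2$, the isotopy plays no role. The vector $\rot_f(\lambda)$ depends continuously on $f$, and for $f=\varphi_1^X$ it is Poincar\'e dual to $[i_X\omega]$ (see \cite[Section 1.2]{GLP}).

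\subsection{The main theorem}

The problem of characterizing the conservative homeomorphisms of $S$ with finitely many periodic points was taken up by Le Calvez \cite{Lec}. The results obtained since then, recalled below, say that such maps share many features with time one maps of flows. It is natural to ask whether this resemblance comes from an actual model.

\begin{question*}
Let $f$ be an area preserving homeomorphism of $S$ with finitely many periodic points. Is some iterate of $f$ conjugate, or at least semi-conjugate by a map homotopic to the identity, to the time one map of a flow?
\end{question*}

We show that the answer is negative, even for smooth maps whose periodic points are all hyperbolic.

\begin{maintheorem}\label{th:main}
There exists a dense $G_\delta$ subset $\cR$ of $\cA$ such that every $f\in\cR$ has the following properties.
\begin{enumerate}
\item The map $f$ has exactly $2g-2$ periodic points, which are hyperbolic fixed points. It is topologically mixing, and its ergodic probability measures are $\lambda$ and the Dirac masses at these points.
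\item Let $(\psi_t)$ be a continuous flow on a boundaryless surface $\Sigma$, compact or not. If $h:S\to\Sigma$ is continuous and $h\circ f^k=\psi_1\circ h$ for some $k\geq1$, then $h$ is constant.
\item No iterate $f^k$, $k\geq 1$, preserves a topological foliation by curves of the complement of a finite set, even if it is allowed to permute the leaves.
\item Every homeomorphism of $S$ that commutes with $f$ is a power of $f$.
\end{enumerate}
Moreover, the set $\{\rot_f(\lambda)\mid f\in\cR\}$ is residual in $H_1(S,\R)$.
\end{maintheorem}

\begin{corollary}
Every element of $\cT$ is a $C^\infty$ limit of area preserving diffeomorphisms with $2g-2$ periodic points for which the question has a negative answer, and which have no square root among the homeomorphisms of $S$.
\end{corollary}

\begin{proof}
Take $f\in\cR$. A map homotopic to the identity is not constant, so (2) gives the first claim. If $\sigma^2=f$, then $\sigma=f^j$ by (4), so $f^{2j-1}=\mathrm{Id}$, which contradicts (1).
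\end{proof}

\begin{remark*}
Le Calvez \cite{Lec} proved that a non wandering homeomorphism of $S$ with finitely many periodic points has an iterate isotopic to the identity relative to its fixed point set. By Guih\'eneuf, Le Calvez and Passeggi \cite{GLP} and by Prasad \cite{Pr}, if this iterate preserves $\lambda$, then the rotation vector of $\lambda$ is not a real multiple of an integral class. Smooth maps with $2g-2$ hyperbolic periodic points appear as the exceptional case in the work of Le Calvez and Sambarino on homoclinic orbits \cite{LS}; see also Bator\'eo \cite{Ba} and Atallah, Bator\'eo and Ferreira \cite{ABF}. To our knowledge, all the previous examples of this kind have an iterate that is the time one map of a flow.
\end{remark*}

\begin{remark*}
On the torus, J\"ager \cite{J} showed that an area preserving irrational pseudo-rotation with bounded deviations is semi-conjugate to a rotation. In higher genus, Guih\'eneuf and Tal \cite{GT} proved that deviations transverse to a minimal non closed tracking lamination are always bounded when the set of contractible fixed points is inessential. They also announce the existence of pseudo-foliations for area preserving homeomorphisms without horseshoe. Theorem~\ref{th:main} shows that such a structure cannot in general be improved to an invariant foliation or to a flow factor.
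\end{remark*}

\begin{remark*}
In genus $0$ and $1$, exotic examples are obtained by the method of Anosov and Katok \cite{AK,FK}, which we use in the Baire category form of Fathi and Herman \cite{FH}. The folding of invariant curves goes back to Handel \cite{H}, and the closest relative of our maps is the decomposition of the torus into pseudo-circles of B\'eguin, Crovisier and J\"ager \cite{BCJ}. These constructions start from a circle action, and $S$ has none.
\end{remark*}

\begin{remark*}
Our construction relies on very good rational approximations of the rotation vector. It says nothing about maps with a prescribed Diophantine rotation vector, nor about real analytic maps.
\end{remark*}

\subsection{Idea of the proof}

We approximate a field of $\cX$ by a field whose rotation vector is rational. Its closed orbits fill annuli, and their period tends to infinity near the ends, because of the saddles. This twist prevents a direct use of the Anosov--Katok method, which needs a large supply of diffeomorphisms commuting with the time one map. However, the period has a minimum in each annulus. The main step is to remove the twist near this minimum while remaining among time one maps of flows. We write $\T=\R/\Z$.

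\begin{maintheorem}\label{th:flat}
Let $I$ be an open interval, $\Omega:I\to(0,+\infty)$ a smooth function, and $X=\Omega(u)\partial_\theta$ on $\T\times I$. Let $I_0\subset I$ be a compact interval whose interior contains a point of local maximum of $\Omega$. For every $r\geq1$ and $\eps>0$, there exist a smooth diffeomorphism $\Psi$ of $\T\times I$ preserving $d\theta\wedge du$ and a smooth function $\Omega_*:I\to(0,+\infty)$ such that, with $Y=\Psi^*(\Omega_*(u)\partial_\theta)$:
\begin{enumerate}
\item $\Psi=\mathrm{Id}$ outside $\T\times I_0$, $\Omega_*=\Omega$ outside $I_0$, and $\Omega_*$ is constant on a non empty open subinterval of $I_0$;
\item $\varphi_1^Y$ is $\eps$-close to $\varphi_1^X$ in the $C^r$ distance;
\item $\varphi_t^Y$ is uniformly $\eps$-close to $\varphi_t^X$ for $|t|\leq 1$.
\end{enumerate}
\end{maintheorem}

If $\Omega''$ does not vanish on $I_0$, this cannot be achieved with $\Psi=\mathrm{Id}$ for $r\geq2$ and $\eps$ small: the invariant circles have to be bent. The sensitivity of invariant curves near an extremum of the twist is well known (see Sim\'o \cite{Si}), and discs of periodic points were produced near elliptic points by Gelfreich and Turaev \cite{GeT}. Here we need an essential annulus, and we need the perturbed map to remain the time one map of a flow with the same zeros. We choose the bending, in Section~\ref{s:flat}, by an averaging argument of the kind used in convex integration \cite{Gr}.

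In the annulus given by Theorem~\ref{th:flat}, we can conjugate the flow so as to fold its orbits, without changing its time one map. A last perturbation makes the rotation vector irrational again and sends the unstable manifolds through the folds (Section~\ref{s:fold}). For a generic $f\in\cA$, every unstable branch therefore accumulates on itself along rapidly oscillating patterns. Assertions (2), (3) and (4) are deduced from this in Section~\ref{s:proof}.

\section{Definitions, notations and preliminaries}

\subsection{Flows without saddle connection}

We will use the following classical result (see \cite{Mai}, and \cite{U} for a survey).

\begin{theorem}\label{th:maier}
If $X\in\cX$, then every half-orbit of $X$ that does not converge to a zero is dense in $S$.
\end{theorem}

In particular $X$ has no closed orbit. It has $2g-2$ zeros by the Poincar\'e--Hopf formula.

Now let $X$ be any conservative field whose zeros are non degenerate saddles, and let $P$ be the set of its zeros. Choose closed $1$-forms $\eta_1,\dots,\eta_{4g-3}$ that vanish near $P$ and whose classes form a basis of $H^1(S,P;\R)$. For $x\in\R^{4g-3}$, define a conservative field $X^x$ by
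\[i_{X^x}\omega=i_X\omega+\textstyle\sum_i x_i\eta_i.\]
For small $x$, it has the same zeros as $X$ and coincides with $X$ near them. Its \emph{period map} is the morphism $H_1(S,P;\Z)\to\R$ given by integrating $i_{X^x}\omega$. The correspondence between $x$ and the period map is an affine isomorphism. So the period map is injective for almost every $x$, and has rational values for a dense set of $x$.

We say that $X$ is \emph{good} if some smooth loop transverse to $X$ meets every non constant orbit that converges to a zero in the past. There are $4g-4$ such orbits, the \emph{unstable separatrices}.

\begin{lemma}\label{le:good}
\leavevmode
\begin{enumerate}
\item Every $X\in\cX$ is good.
\item If $X$ is good and $x$ is small, then $X^x$ is good. If moreover its period map is injective, then $X^x\in\cX$. In particular $\varphi_1^X\in\cA$.
\item The maps $f\in\cT$ whose invariant probability measures are the convex combinations of $\lambda$ and of Dirac masses at fixed points are dense in $\cA$.
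\end{enumerate}
\end{lemma}

\begin{proof}
(1) Closing up a long segment of a dense orbit in a flow box gives a transverse loop. The unstable separatrices are dense, so they meet it.

(2) Compact pieces of separatrices vary continuously with $x$, so the same loop works for $X^x$. A saddle connection has period zero. If the period map is injective, its closure is therefore a loop, null-homologous in $S$. But it crosses the transverse loop at least once, and always in the same direction. This is a contradiction.

(3) Let $X\in\cX$. For small $x$, the first return map of $X^x$ to a suitable transverse segment is an exchange of $4g-3$ intervals with a fixed irreducible permutation, whose lengths are the periods of a basis of $H_1(S,P;\Z)$ (see \cite{U}). By the theorem of Masur and Veech \cite{Mas,V}, such an exchange is uniquely ergodic for almost every choice of lengths. So there are fields $Y\in\cX$ arbitrarily close to $X$ such that $\lambda$ is the only probability measure invariant by the flow of $Y$ that gives no mass to $P$. As this flow is ergodic, $\varphi^Y_t$ is ergodic for $\lambda$ for all but countably many $t$ \cite{PS}. Choose such a $t$ close to $1$. If $\mu$ is $\varphi_t^Y$-invariant and $\mu(P)=0$, then $\frac1t\int_0^t(\varphi^Y_s)_*\mu\,ds=\lambda$. Since $\lambda$ is extremal among $\varphi_t^Y$-invariant probability measures, we get $\mu=\lambda$. Finally $\varphi_t^Y=\varphi_1^{tY}\in\cT$.
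\end{proof}

\subsection{Unstable branches}\label{ss:branches}

Let $\cO$ be the open set of maps $f\in\Diff^\infty_{\omega,*}(S)$ having exactly $2g-2$ fixed points, all hyperbolic with positive eigenvalues. It contains $\cT$.

Let $z$ be a fixed point of $f\in\cO$, and $v$ a unit eigenvector at $z$ for the eigenvalue $\Lambda>1$. There is a unique smooth parametrization $\xi:\R\to W^u(z)$ such that $\xi(0)=z$, $\xi'(0)=v$ and $f(\xi(x))=\xi(\Lambda x)$. It depends continuously on $f$, uniformly on compact sets (see \cite{CFL}). We call $w(t)=\xi(\Lambda^t)$ an \emph{unstable branch} of $f$, and use the same name for its image. It is an injective immersion of $\R$ with
\[f(w(t))=w(t+1).\]
There are $4g-4$ unstable branches. The \emph{stable branches} of $f$ are the unstable branches of $f^{-1}$. If $f=\varphi_1^X$ with $X\in\cX$, the uniqueness of $\xi$ gives $\varphi_s^X(\xi(x))=\xi(\Lambda^s x)$, so that $\varphi^X_s(w(t))=w(t+s)$.

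\subsection{Flow boxes}

Let $(\psi_t)$ be a continuous flow on a boundaryless surface. By a theorem of Whitney \cite{W} (see also \cite[Chapter 1]{ABZ}), every point that is not fixed by the flow has a \emph{flow box}. This is a homeomorphism $\Phi$ from $(-\eta,\eta)\times(-1,1)$ onto an open neighborhood of the point, such that $\Phi(t,e)=\psi_t(\Phi(0,e))$.

A leaf of a topological foliation meets a chart in countably many plaques. Hence an arc contained both in a leaf and in a chart lies in a single plaque.

\section{Removing the twist near a maximum}\label{s:flat}

This section is devoted to Theorem~\ref{th:flat}. To a function $K(\theta,u)$ we associate the Hamiltonian vector field $X_K=\partial_uK\,\partial_\theta-\partial_\theta K\,\partial_u$.

\subsection{An averaging lemma}

Let $K_0$ be a smooth function near $0\in\R$ with $K_0(u)=cu^3+O(u^4)$ and $c>0$. The function
\[V_\delta(v)=\delta^{-3}K_0(\delta v)+v\]
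extends smoothly to $\delta=0$ by $V_0(v)=cv^3+v$. Its inverse $G_\delta(s)$ is defined and smooth in $(\delta,s)$ in a neighborhood of $\{0\}\times\R$.

\begin{lemma}\label{le:average}
For every $N\geq3$, there is a family of smooth functions $A_\delta:\T\to\R$, defined for small $\delta$ and bounded in the $C^\infty$ topology, such that
\[\int_\T G_\delta^{(j)}(A_\delta(\theta))\,d\theta=0\qquad\text{for }2\leq j\leq N.\]
\end{lemma}

\begin{proof}
Set $\Gamma_\delta=(G_\delta'',\dots,G_\delta^{(N)})$, with values in $\R^{N-1}$. The function $G_0$ is odd and real analytic. At $+\infty$, it has a convergent expansion in powers of $s^{-1/3}$ with leading term $(s/c)^{1/3}$, so $G_0^{(j)}(s)\sim c_js^{1/3-j}$ with $c_j\neq0$. This has two consequences. First, the functions $G_0^{(j)}$, $j\geq 2$, are linearly independent on $\R$, hence on every non trivial interval. Second, $\Gamma_0$ is integrable and $\int_\R\Gamma_0=0$. It follows that no non zero linear form is non negative on $\Gamma_0(\R)$. Thus $0$ is interior to the convex hull of $\Gamma_0(\R)$.

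Consider the set of vectors $\int_0^1\Gamma_0(A(\theta))\,d\theta$, where $A$ is smooth on $[0,1]$ and vanishes near the endpoints. It is convex, because such functions can be rescaled and concatenated, and its closure contains $\Gamma_0(\R)$. A convex subset of $\R^{N-1}$ has the same interior as its closure, so this set contains $0$. We get $A_0\in C^\infty(\T)$ with $\int_\T\Gamma_0(A_0)=0$. Since $G_0'''(0)=-6c$, the function $A_0$ is not identically zero, hence not constant.

The linear map $B\mapsto\int_\T\Gamma_0'(A_0)\,B$ from $C^\infty(\T)$ to $\R^{N-1}$ is onto. Otherwise some non zero linear form would vanish on $\Gamma_0'$ over the interval $A_0(\T)$. Choose $B_1,\dots,B_{N-1}$ whose images form a basis, and apply the implicit function theorem at $(0,0)$ to
\[(\delta,y)\longmapsto\int_\T\Gamma_\delta\Big(A_0+\sum_i y_iB_i\Big).\]
It gives the required family $A_\delta=A_0+\sum_iy_i(\delta)B_i$.
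\end{proof}

\subsection{Proof of Theorem~\ref{th:flat}}

We may suppose that the local maximum is at $u=0$. After adding to $\Omega$ a $C^\infty$-small function supported in $I_0$, we may also suppose that
\[\nu:=\Omega(0)\in\Q,\qquad\Omega'(0)=0,\qquad \Omega''(0)<0.\]
It is enough to treat the case $\eps<\nu$, and to obtain (2) and (3) with $10\eps$ in place of $\eps$.

Choose an integer $q>1/\eps$ with $q\nu\in\Z$. Choose $a\in(0,\eps)$ with $[-a,a]\subset I_0$ and $0<\nu-\Omega(u)<\eps$ for $0<|u|\leq a$. Set
\[K_0(u)=\int_0^u(\nu-\Omega),\qquad R(\theta,u)=(\theta+\nu,u).\]
Then $K_0(u)=cu^3+O(u^4)$ with $c>0$, and $\varphi_1^X=R\circ\varphi_{-1}^{X_{K_0}}$. All further modifications take place in $\T\times(-a,a)$.

\medskip
\noindent\emph{Step 1: bending the circles.}
Apply Lemma~\ref{le:average} with $N=r+2$. Let $\chi$ be a smooth function supported in $(-a,a)$ and equal to $1$ on $[-a/2,a/2]$. For $\delta>0$, set
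\[K(\theta,u)=K_0(u)+\chi(u)\big(\delta^2u-\delta^3A_\delta(q\theta)\big).\]
As $\delta\to0$, the function $K$ tends to $K_0$ in the $C^\infty$ topology. For small $\delta$ we have
\[0<\partial_uK<\eps\quad\text{on }\T\times[-a,a].\]
Indeed, $\partial_uK=K_0'+\delta^2$ for $|u|\leq a/2$, and $K_0'$ is bounded away from $0$ for $a/2\le|u|\le a$.

Let $U(\theta,\cdot)$ be the inverse of $K(\theta,\cdot)$, and set $J(E)=\int_\T U(\theta,E)\,d\theta$. The function $J$ is an increasing diffeomorphism from $[K_0(-a),K_0(a)]$ to $[-a,a]$. When $|\delta v|\leq a/2$, we have $K(\theta,\delta v)=\delta^3\big(V_\delta(v)-A_\delta(q\theta)\big)$. Therefore, for small $\delta$ and $|E|\leq\delta^3$,
\[U(\theta,E)=\delta\,G_\delta\big(\delta^{-3}E+A_\delta(q\theta)\big).\]
The choice of $A_\delta$ gives
\begin{equation}\label{eq:flatJ}
J^{(j)}(0)=0\qquad\text{for }2\leq j\leq N.
\end{equation}

\medskip
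\noindent\emph{Step 2: the new flow.}
Writing $E=K(\theta,u)$, define
\[\Psi(\theta,u)=\big(\Theta(\theta,E),J(E)\big),\qquad \Theta(\theta,E)=\frac1{J'(E)}\int_0^\theta\partial_EU(s,E)\,ds.\]
This is a diffeomorphism of $\T\times[-a,a]$. It preserves the area, because
\[d\Theta\wedge dJ=\partial_EU\,d\theta\wedge dE=d\theta\wedge du.\]
It is the identity near the boundary, where $K$ does not depend on $\theta$, and we extend it by the identity. Since $U$ is $1/q$-periodic in $\theta$, we have $\Theta(\theta+1/q,E)=\Theta(\theta,E)+1/q$. Hence $\Psi$ commutes with $R$, and $|\Theta-\theta|\leq1/q$.

Let $K_1=J^{-1}$, seen as a function of $u$. Then $K=K_1\circ\Psi$, and $K_1=K_0$ near $\pm a$. As $J'(E)$ is an average of $1/\partial_uK$, we have $0<K_1'<\eps$. Define a smooth positive function $\Omega_1$ by $\Omega_1=\nu-K_1'$ on $[-a,a]$ and $\Omega_1=\Omega$ elsewhere, and set $Y_1=\Psi^*(\Omega_1\partial_\theta)$. On $\T\times[-a,a]$,
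\[\varphi_1^{Y_1}=\Psi^{-1}\circ R\circ\varphi_{-1}^{X_{K_1}}\circ\Psi=R\circ\varphi_{-1}^{X_K}.\]
We can thus fix $\delta$ so that $\varphi_1^{Y_1}$ is $\eps$-close to $\varphi_1^X$ in the $C^r$ distance.

Both flows preserve $\T\times[-a,a]$. On this annulus and for $|t|\leq1$, the flow of $X$ increases $\theta$ by $t\nu$ up to an error of $\eps$, and the flow of $Y_1$ does so up to an error of $\eps+2/q$. Since $a<\eps$, the two flows are $6\eps$-close for these times.

\medskip
\noindent\emph{Step 3: flattening.}
Set $u_1=J(0)$. By \eqref{eq:flatJ}, the derivatives of $K_1$ of orders $2,\dots,N$ vanish at $u_1$, so $\Omega_1(u)-\Omega_1(u_1)=O(|u-u_1|^N)$. The function
\[\Omega_*(u)=\Omega_1(u)-\chi\Big(\frac{u-u_1}\rho\Big)\big(\Omega_1(u)-\Omega_1(u_1)\big)\]
is constant near $u_1$, and $\|\Omega_*-\Omega_1\|_{C^r}=O(\rho^{N-r})$ as $\rho\to0$. The diffeomorphism $\Psi$ is now fixed, so $Y=\Psi^*(\Omega_*\partial_\theta)$ tends to $Y_1$ in the $C^r$ topology. Any small enough $\rho$ concludes the proof. \qed

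\section{Folding the unstable branches}\label{s:fold}

For integers $L,m\geq1$, let $\cG(L,m)$ be the set of maps $f\in\cO$ for which there is an integer $p\geq m$ with the following property: for every unstable branch $w$ and every $p'\in\{p,p+1\}$, there exists $\tau\in\R$ such that
\begin{equation}\label{eq:fold}
d\big(w(\tau+t),\,w(t+L\sin2\pi p't)\big)<\frac1m\qquad\text{for }|t|\leq m.
\end{equation}
This set is open, because the branches depend continuously on $f$.

\begin{proposition}\label{prop:fold}
The set $\cG(L,m)\cap\cT$ is dense in $\cA$.
\end{proposition}

Fix $X\in\cX$ and an open neighborhood $\cV\subset\cO$ of $\varphi_1^X$. We must find an element of $\cG(L,m)\cap\cT$ in $\cV$. Let $w_1,\dots,w_{4g-4}$ be the unstable branches of $\varphi_1^X$, and set $M=m+L$ and $\eps=1/(6m)$. Shrinking $\cV$, we can suppose that the branches $w_i'$ of every map in $\cV$ satisfy
\begin{equation}\label{eq:close}
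d(w_i'(t),w_i(t))<\eps\qquad\text{for }|t|\leq M.
\end{equation}

\begin{lemma}\label{le:follow}
There exists $\eps_0>0$ with the following property. Let $Y$ be a smooth vector field whose zeros are non degenerate saddles, and such that
\begin{equation}\label{eq:flowclose}
\max_{|t|\leq1,\ z\in S}d\big(\varphi_t^Y(z),\varphi_t^X(z)\big)<\eps_0.
\end{equation}
Then, for every $i$, every closed orbit of $Y$ contains a point $z$ such that $d(\varphi^Y_t(z),w_i(t))<\eps$ for $|t|\leq M$.
\end{lemma}

\begin{proof}
Let $U_i$ be the set of points $z$ such that $d(\varphi^X_t(z),w_i(t))<\eps/2$ for $|t|\leq M$. It is open and contains $w_i(0)$. Let $D$ be a union of disjoint open discs around the zeros of $X$. By Theorem~\ref{th:maier}, the $X$-orbit of every point of $S\setminus D$ is dense, so it meets every $U_i$.

As $\eps_0\to0$, condition \eqref{eq:flowclose} forces the two flows to be close on any bounded interval of time. By compactness of $S\setminus D$, if $\eps_0$ is small, then the $Y$-orbit of every point of $S\setminus D$ meets every $U_i$, and the flows are $\eps/2$-close for $|t|\leq M$. It remains to note that a closed orbit of $Y$ is not contained in $D$, since it would then bound a disc in which the indices of the zeros add up to $1$.
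\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fold}]
Say that a conservative field is \emph{admissible} if it is good, satisfies \eqref{eq:flowclose}, and has its time one map in $\cV$. The field $X$ is admissible by Lemma~\ref{le:good}.

\medskip
\noindent\emph{Step 1: a rational rotation vector.}
Choose a small $x$ such that $X_1=X^x$ is admissible and has rational periods. A multiple of $i_{X_1}\omega$ is the differential of a Morse function $S\to\T$, whose level sets are invariant. So every separatrix is a saddle connection, and the complement of the zeros and separatrices is a finite union of open annuli filled by closed orbits (compare \cite[Section 1.2]{GLP}).

Let $C$ be one of these annuli. Each end of $C$ accumulates on a saddle, so the period tends to infinity at both ends. In action-angle coordinates we have $C=\T\times I$, $\omega=d\theta\wedge du$ and $X_1=\Omega(u)\partial_\theta$, where $\Omega$ is positive and tends to $0$ at both ends of $I$. Thus $\Omega$ has a maximum.

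In Steps 2 and 3 we only multiply the field by positive functions equal to $1$ outside compact subsets of $C$, and transport it by diffeomorphisms compactly supported in $C$. These operations do not affect the zeros or the separatrices, and they send transverse loops to transverse loops. So all the fields that we obtain are good.

\medskip
\noindent\emph{Step 2: two annuli of periodic points.}
By Theorem~\ref{th:flat}, we can replace $X_1$ with an admissible field which, in new area preserving coordinates $(\theta,u)$, is a constant field $\Omega_0\partial_\theta$ on a subannulus $\T\times I'$. Fix two disjoint compact intervals $I_0,I_1$ in the interior of $I'$, with midpoints $u_0,u_1$.

For a large integer $p\geq m$ and $j\in\{0,1\}$, set $p_j=p+j$ and let $q_j$ be the integer part of $p_j/\Omega_0$. Then $p_j/q_j\to\Omega_0$ as $p\to\infty$. Using fixed cut-off functions of $u$, modify the speed so that it equals $p_j/q_j$ on $I_j$. The modification tends to $0$ in the $C^\infty$ topology as $p\to\infty$. We fix $p$ so large that the resulting field $X_2$ is admissible and satisfies $\|X_2\|_\infty/p<\eps$.

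On $\T\times I_j$ we use the coordinates
\[s=\frac{q_j}{p_j}\,\theta\in\R\Big/\frac{q_j}{p_j}\Z,\qquad E=\frac{p_j}{q_j}(u-u_j),\]
in which $\omega=ds\wedge dE$ and $X_2=\partial_s$. Apply Lemma~\ref{le:follow} to the closed orbit $\{E=0\}$, and move the point it gives along this orbit by a time at most $1/p$. We obtain, for every $i$, a point $z_{i,j}=(s_{i,j},0)$ with $p_js_{i,j}\in\Z$ and
\begin{equation}\label{eq:follow}
d\big(\varphi_t^{X_2}(z_{i,j}),w_i(t)\big)<2\eps\qquad\text{for }|t|\leq M.
\end{equation}

\medskip
\noindent\emph{Step 3: the conjugation.}
Let $\chi(E)$ be a cut-off function, equal to $1$ near $0$ and supported in the interior of the range of $E$. Let $\rho>0$ be small. The time one map of the Hamiltonian
\[\frac{\rho L}{2\pi p_j}\,\chi(E)\cos(2\pi p_js)\]
sends $(s,0)$ to $(s,\rho L\sin2\pi p_js)$. Compose it with a shear $(s,E)\mapsto(s+b(E),E)$, where $b$ is smooth, supported in the interior of the range of $E$, and equal to $E/\rho$ for $|E|\leq\rho L$. We get an area preserving diffeomorphism $H_j$, supported in $\T\times I_j$, such that
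\[H_j(s,0)=\big(s+L\sin2\pi p_js,\ \rho L\sin2\pi p_js\big).\]
It commutes with the translation of $s$ by $1/p_j$, hence with $\varphi_1^{X_2}$.

Let $H=H_0\circ H_1$ and $X_3=H_*X_2$. This field is good and has the same time one map as $X_2$. As $H$ fixes $z_{i,j}$, we have
\[\varphi_t^{X_3}(z_{i,j})=H_j(s_{i,j}+t,0)=\big(s_{i,j}+t+L\sin2\pi p_jt,\ \rho L\sin2\pi p_jt\big).\]
If $\rho$ is small enough, this point is $\eps$-close to $\varphi^{X_2}_{t+L\sin2\pi p_jt}(z_{i,j})$. By \eqref{eq:follow},
\[d\big(\varphi_t^{X_3}(z_{i,j}),\,w_i(t+L\sin2\pi p_jt)\big)<3\eps\qquad\text{for }|t|\leq m.\]

\medskip
\noindent\emph{Step 4: back to $\cX$.}
By Lemma~\ref{le:good}, there are fields $X_4\in\cX$ arbitrarily close to $X_3$. Choose one such that $\varphi_1^{X_4}\in\cV$, and such that the last inequality still holds for $X_4$ and all points of a neighborhood of $z_{i,j}$, for all $i$ and $j$. The branch $w_i'$ of $\varphi_1^{X_4}$ is a dense orbit of $X_4$, so $w_i'(\tau)$ lies in this neighborhood for some $\tau$. With \eqref{eq:close}, we get
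\[d\big(w_i'(\tau+t),\,w_i'(t+L\sin2\pi p_jt)\big)<4\eps<\frac1m\qquad\text{for }|t|\leq m.\]
Thus $\varphi_1^{X_4}\in\cG(L,m)$.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\subsection{The residual set}

Let $\cR$ be the set of maps $f\in\cA$ satisfying the following conditions.
\begin{itemize}
\item[(R1)] $f^n\in\cO$ for every $n\geq1$.
\item[(R2)] For every stable or unstable branch $w$, the set $w([0,+\infty))$ is dense.
\item[(R3)] The invariant probability measures of $f$ form the simplex $\Delta(f)$ spanned by $\lambda$ and the Dirac masses at the fixed points.
\item[(R4)] The coordinates of $\rot_f(\lambda)$ in a basis of $H_1(S,\Z)$ are linearly independent over $\Q$.
\item[(R5)] $f$ and $f^{-1}$ belong to $\cG(L,m)$ for all $L,m\geq1$.
\end{itemize}

Each condition defines a countable intersection of open dense subsets of $\cA\cap\cO$, which is itself open and dense in $\cA$. For (R1) and (R2), this is because they hold on $\cT$ and the branches vary continuously. For (R3), the set of maps all of whose invariant measures are at distance less than $1/m$ from $\Delta(f)$, for a metric inducing the weak$^*$ topology, is open; it is dense by Lemma~\ref{le:good}(3). Condition (R4) is a countable intersection of open conditions and holds for time one maps of fields with injective period map. For (R5), we use Proposition~\ref{prop:fold} and the fact that $f\mapsto f^{-1}$ is a homeomorphism of $\cA$. So $\cR$ is a dense $G_\delta$ subset of $\cA$.

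From now on we fix $f\in\cR$. By (R2), any two non empty open sets meet the stable and the unstable manifold of a given fixed point, so $f$ is topologically mixing by the inclination lemma. Together with (R1) and (R3), this proves assertion (1).

We will use the following observation twice. If $\alpha=w([a,b])$ is an arc of an unstable branch, with $0<b-a\leq1$, and if $\tau\in\R$, then there is $n\in\Z$ such that
\begin{equation}\label{eq:shift}
f^n(\alpha)=w(\tau+I),\quad\text{where $I\subset[0,2]$ is an interval of length $b-a$.}
\end{equation}

\subsection{Flow factors}

\begin{lemma}\label{le:spread}
Let $\alpha$ be a non trivial arc of an unstable branch. For every $k\geq1$ and $\eps>0$, there exists $n\in\Z$ such that $f^{kn}(\alpha)$ is $\eps$-dense in $S$.
\end{lemma}

\begin{proof}
By uniform continuity of $f,\dots,f^{k-1}$, it suffices to treat the case $k=1$. We can suppose that $\alpha=w([a,b])$ with $b-a\leq1$. Choose $L\geq2$ such that $w([0,L])$ is $\eps/2$-dense, and $m>\max\big(2,2/\eps,1/(b-a)\big)$. Take $p$ and $\tau$ as in \eqref{eq:fold}, with $p'=p$, and then $n$ and $I$ as in \eqref{eq:shift}. The interval $I$ contains a full period of $\sin2\pi pt$, so its image by $t\mapsto t+L\sin2\pi pt$ contains $[0,L]$. Hence every point of $w([0,L])$ is $\eps/2$-close to $f^n(\alpha)$.
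\end{proof}

\begin{proof}[Proof of assertion (2)]
Set $F=f^k$. Let $W$ be an unstable branch of a fixed point $z_0$, and set $y_0=h(z_0)$. Since $\psi_1(y_0)=y_0$, the orbit $O$ of $y_0$ under the flow is a point or a closed orbit, and $\psi_1$ fixes it pointwise. For every $z\in W$, we have $\psi_{-n}(h(z))\to y_0$ as $n\to+\infty$.

We claim that $h$ maps some non trivial arc $\alpha\subset W$ into a bounded piece of orbit $\psi_{[-T,T]}(y)$. If all the points of $h(W)$ are fixed by the flow, then $h(W)=\{y_0\}$ and the claim holds. Otherwise, there are a flow box $\Phi$ and a non trivial arc $\alpha\subset W$ such that $h(\alpha)$ lies in the image of $\Phi$. The projection of $\Phi^{-1}(h(\alpha))$ on the second factor is an interval. It suffices to show that it is a point.

Suppose that its interior $I$ is not empty, and consider the open set $V=\Phi((-\eta,\eta)\times I)$. Every $y\in V$ can be written $\psi_t(h(z))$ with $z\in\alpha$, so $\psi_{-n}(y)$ converges to a point of $O$. In particular, the points of $V$ that are negatively recurrent for $\psi_1$ belong to $O$. By Poincar\'e's recurrence theorem, the negatively recurrent points of $F$ are dense in the open set $h^{-1}(V)$, and their images are negatively recurrent for $\psi_1$. As $O$ is compact, we get $h(S)\cap V\subset O$. So $O$ meets, hence contains, the orbit segment $\Phi((-\eta,\eta)\times\{e\})$ for every $e\in I$. A closed orbit cannot contain uncountably many disjoint segments. The claim is proved.

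Fix $z\in\alpha$. For every $n\in\Z$, we have
\[h(F^n(\alpha))=\psi_n(h(\alpha))\subset\psi_{[-2T,2T]}\big(h(F^n(z))\big).\]
By Lemma~\ref{le:spread}, there is a sequence of integers $n$ along which $F^n(\alpha)$ tends to $S$ in the Hausdorff distance and $F^n(z)$ converges. In the limit, $h(S)$ is contained in a single orbit of the flow. This orbit contains $y_0$, so it is $O$, and therefore $h\circ F=h$. It follows that $h=y_0$ on $W$, which is dense.
\end{proof}

\subsection{Invariant foliations}

Suppose that $F=f^k$ preserves a topological foliation $\cF$ of the complement of a finite set. This set is $F$-invariant, so it consists of fixed points of $f$.

\begin{lemma}\label{le:noleaf}
No non trivial arc of a stable or unstable branch is contained in a leaf of $\cF$.
\end{lemma}

\begin{proof}
By (R5), it is enough to consider an arc $\alpha=w([a,b])$ of an unstable branch, with $b-a\le1$. Suppose that it lies in a leaf. For each large $m$, take $p_m$ and $\tau_m$ as in \eqref{eq:fold} with $L=1$, and $n_m$ and $I_m$ as in \eqref{eq:shift}. The interval $I_m$ contains a full period of $\sin2\pi p_mt$ centered at a maximum $t_m$. Passing to a subsequence, we can suppose that $t_m\to t_*$ and that $n_m$ is constant modulo $k$. The arcs $f^{n_m}(\alpha)$ then lie in leaves of one and the same foliation $\cF'=f^{n_m}(\cF)$.

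Choose $\eta\in(0,1)$ such that $w([t_*+1-\eta,t_*+1])$ is contained in a chart of $\cF'$. Let $I'_m\subset I_m$ be the connected component of $\{t\mid\sin2\pi p_mt\geq1-\eta\}$ that contains $t_m$. By \eqref{eq:fold}, for large $m$ the arc $w(\tau_m+I_m')$ is contained in the chart, hence in a plaque. Both of its endpoints tend to $w(t_*+1-\eta)$. An arc in a plaque is the segment between its endpoints, so the whole arc tends to this point. But $w(\tau_m+t_m)$ tends to the different point $w(t_*+1)$.
\end{proof}

\begin{proof}[Proof of assertion (3)]
By the Hartman--Grobman theorem, there is a topological chart $[-1,1]^2$ at a fixed point in which $F(x,y)=(2x,y/2)$. Let $\ell$ be a small non trivial arc of leaf starting at $(1/2,0)$. By Lemma~\ref{le:noleaf}, it is not contained in the horizontal axis, and by symmetry we can suppose that it meets $\{y>0\}$.

Choose $\eta\in(0,1/2)$ such that the segment $\{0\}\times[1/2,1/2+\eta]$ is contained in a chart of $\cF$. For large $n$, the arc $\ell$ has a subarc $\ell_n$ that joins the two sides of the strip $\{1/2\leq2^ny\leq1/2+\eta\}$ inside this strip. The arcs of leaves $F^{-n}(\ell_n)$ converge to the segment in the Hausdorff distance. For large $n$ each of them lies in a plaque of the chart, so the segment lies in a plaque. As it is an arc of a stable branch, this contradicts Lemma~\ref{le:noleaf}.
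\end{proof}

\subsection{The centralizer}

Let $\sigma$ be a homeomorphism commuting with $f$. It permutes the fixed points and the germs of their local stable and unstable manifolds, since these are defined topologically. So it permutes the unstable branches.

\begin{lemma}\label{le:branch}
If $\sigma$ preserves an unstable branch, then it is a power of $f$.
\end{lemma}

\begin{proof}
Write $\sigma(w(t))=w(\kappa(t))$, where $\kappa$ is a bijection of $\R$ with $\kappa(t+1)=\kappa(t)+1$. Since $\sigma$ preserves the germ of the local unstable manifold, $\kappa$ is continuous near $-\infty$, hence everywhere. So it is an increasing homeomorphism.

We use \eqref{eq:fold} with $L=1$ and $m\to\infty$. The integer $p_m$ being given by the definition of $\cG(1,m)$, we let $p$ stand either for $p_m$ or for $p_m+1$. Write the corresponding $\tau$ as $n+s$, with $n\in\Z$ and $s\in[0,1)$, and set $\kappa_s(t)=\kappa(t+s)-s$. Then
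\[\sigma(w(\tau+t))=w(\tau+\kappa_s(t)).\]
For $t\in[0,1]$, we apply \eqref{eq:fold} to both sides. The map $\sigma$ is uniformly continuous, and $w$ is an embedding on compact intervals, so we obtain
\begin{equation}\label{eq:commute}
\kappa(t+\sin2\pi pt)=\kappa_s(t)+\sin\big(2\pi p\kappa_s(t)\big)+o(1).
\end{equation}
This holds uniformly on $[0,1]$, hence on $\R$ by periodicity.

At the points where $\sin2\pi pt=1$, equation \eqref{eq:commute} gives $\kappa(t)\leq\kappa_s(t)+o(1)$. At the points where $\sin2\pi pt=-1$, it gives $\kappa(t)\geq\kappa_s(t)+o(1)$. Both sets of points are $1/p$-dense and the maps $\kappa_s$ are uniformly equicontinuous, so $\kappa_s-\kappa$ tends uniformly to $0$. Going back to \eqref{eq:commute}, we find that
\[\sin\big(2\pi p\kappa_s(t)\big)=\pm1+o(1)\qquad\text{when }\sin2\pi pt=\pm1.\]
So, for large $m$, the function $\sin(2\pi p\kappa_s)$ has at least $2p(b-a)-2$ zeros in a given interval $[a,b]$. As $\kappa_s$ is increasing, it has at most $2p(\kappa_s(b)-\kappa_s(a))+1$ zeros there. Dividing by $2p$ and passing to the limit, we get $\kappa(b)-\kappa(a)\geq b-a$ for all $a<b$. Since $\kappa(t+1)=\kappa(t)+1$, this forces $\kappa(t)=t+c$ for some $c\in\R$.

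Now \eqref{eq:commute} says that $\sin2\pi p(t+c)-\sin2\pi pt$ tends uniformly to $0$, that is, $pc\to0$ in $\T$. This is true for both $p=p_m$ and $p=p_m+1$, so $c\in\Z$. Thus $\sigma=f^c$ on a dense set, hence everywhere.
\end{proof}

\begin{proof}[Proof of assertion (4)]
The measure $\sigma_*\lambda$ is $f$-invariant and has no atom, so it equals $\lambda$ by (R3). Consequently the action of $\sigma$ on $H_1(S,\R)$ fixes $\rot_f(\lambda)$. This action is given by an integer matrix, so it is trivial by (R4). In particular $\sigma$ preserves the orientation, and its Lefschetz number is $2-2g<0$.

Suppose that $\sigma$ is not a power of $f$. We will get a contradiction by showing that its fixed points are isolated and have index $1$. Some power $\sigma^N$, $N\geq1$, preserves a branch, so $\sigma^N=f^j$ for some $j\in\Z$ by Lemma~\ref{le:branch}.

If $j=0$, then $\sigma$ is a non trivial orientation preserving homeomorphism of finite order. It is conjugate to a rotation near each of its fixed points, and we are done.

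If $j\neq0$, every fixed point of $\sigma$ is a fixed point of $f$. By Lemma~\ref{le:branch}, $\sigma$ exchanges the two unstable branches of such a point. As it preserves the orientation, it also exchanges the two stable branches. So, in a Hartman--Grobman chart, $\sigma$ sends each quadrant into the opposite one near the origin. The vector $\sigma(z)-z$ then points inward along small circles centered at the origin, and the index is $1$.
\end{proof}

\subsection{The rotation vectors}

It remains to prove the last sentence of Theorem~\ref{th:main}. Consider the continuous map $\pi:\cA\to H_1(S,\R)$ defined by $\pi(f)=\rot_f(\lambda)$.

Its image is dense. Indeed, for a given complex structure on $S$, every class in $H^1(S,\R)$ is the real part of a holomorphic $1$-form, and the forms with simple zeros are dense among holomorphic forms. Such a form can be rotated by an arbitrarily small angle so as to define a field of $\cX$.

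The image of a non empty open subset of $\cA$ has non empty interior. Indeed, such a set contains $\varphi_1^X$ for some $X\in\cX$. By Lemma~\ref{le:good}, it contains $\varphi_1^{X^x}$ for every small $x$, and the rotation vectors of these maps fill a neighborhood of $\pi(\varphi_1^X)$. It follows that the preimage by $\pi$ of a meager set is meager.

The set $\pi(\cR)$ is analytic, so it has the Baire property. If it were not residual, it would be meager in some non empty open set $V$. Then $\cR$ would be meager in the non empty open set $\pi^{-1}(V)$, which contradicts Baire's theorem. This completes the proof of Theorem~\ref{th:main}. \qed

\end{document}
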